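\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[ruled,vlined,linesnumbered,noend]{algorithm2e}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[numberlike=theorem]{lemma}
\declaretheorem[numberlike=theorem]{corollary}

\newcommand{\Ot}{\tilde O}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title{Maximum Weight Matching in the CONGEST Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study exact matching in a CONGEST network with $n$ nodes, $m$ edges, and integer weights bounded by $\poly n$. We give a randomized algorithm that finds a maximum weight matching of any graph, bipartite or not, in $\Ot(n)$ rounds. More precisely, it takes $\Ot(\mu)$ rounds, where $\mu$ is the largest number of edges in a matching. In the worst case this is optimal up to polylogarithmic factors. To our knowledge, the best previous bound for general weighted graphs was the trivial $O(m)$, and $\Ot(\mu)$ was known only for unit weights~\cite{IKY24}.

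Like the distributed minimum cost flow algorithm of de Vos~\cite{dV23}, we pay for the rank of a matrix and not for its number of rows. We apply a rank argument to the weighted Tutte matrix. This shows that every weighted graph with $k$ terminals has a subgraph of maximum degree $k+1$ that preserves the optimal perfect matching weight after the removal of any set of terminals. We then use such subgraphs to thin out the network until one node can collect it.
\end{abstract}

\section{Introduction}

In the CONGEST model~\cite{Pel00}, the input is a simple connected graph that also serves as the communication network. Its $n$ nodes work in synchronous rounds, and in each round an edge carries $O(\log n)$ bits in each direction. Any graph problem can be solved in $O(m)$ rounds by sending all edges to one node. For some problems, such as minimum vertex cover, this quadratic bound is nearly tight~\cite{CKP17}. For maximum cardinality matching it is not: a series of papers~\cite{AKO18,BKS19,KI22,IKY24} has brought the round complexity down to $\Ot(n)$. For maximum \emph{weight} matching in general graphs, we are not aware of any earlier subquadratic bound.

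For bipartite graphs, weighted matching is a minimum cost flow problem. De Vos~\cite{dV23} solves it in $n^{1/2+o(1)}(\sqrt n+D)$ rounds, where $D$ is the diameter, by implementing the interior point method of Lee and Sidford~\cite{LS14}. That method gives each row of the constraint matrix, that is, each edge, a \emph{Lewis weight} which measures its importance. These weights sum to the rank of the matrix. As a result, the number of iterations depends on the rank $n$ and not on the number of edges.

The algorithm does not extend to general graphs, whose matching polytope has no linear description of polynomial size~\cite{Rot17}. In this paper our cost also depends on a rank, but we use no linear program. We work over the field of rational functions, where the role of Lewis weights is played by a set of rank many rows that control all the others without any loss. This lets us discard edges while preserving the exact optimum.

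\subsection{Our Results}

Edge weights are integers of absolute value at most $W\geq 2$, and each node initially knows the weights of its own edges. The notation $\Ot(\cdot)$ hides factors polylogarithmic in $n$. \emph{With high probability} means with probability at least $1-n^{-C}$, for any desired constant $C$. We write $\mu\leq n/2$ for the largest number of edges in a matching. Our main result is the following.

\begin{restatable}{theorem}{thmMain}\label{thm:main}
There is a CONGEST algorithm that, with high probability, computes a maximum weight matching of a graph $G=(V,E,w)$ in $\Ot(\mu\log W)$ rounds. At the end, every node knows whether it is matched and to whom.
\end{restatable}

For $W\leq\poly n$, the bound is tight up to polylogarithmic factors as a function of $n$ or of $\mu$. To see this, take an even cycle in which one edge has weight $1$ or $3$ and all other edges have weight~$2$. The optimum is unique, and whether it contains the opposite edge depends on that one weight. So $\Omega(n)=\Omega(\mu)$ rounds are needed. We do not settle whether a sublinear number of rounds suffices when $D$ is small. The model does not charge for local computation, but ours is polynomial in $n$ and $W$.

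In undirected graphs, shortest paths with negative weights are a matching problem. This gives the following consequence.

\begin{restatable}{corollary}{corPath}\label{cor:path}
Let $G$ be an undirected weighted graph without cycles of negative weight, and let $s\neq t$ be nodes. With high probability, a simple $s$-$t$ path of minimum weight can be computed in $\Ot(n\log W)$ rounds in the CONGEST model.
\end{restatable}

Both statements follow from an algorithm for perfect matchings. We will run it on networks of different sizes, so we call the number of nodes $N$. The parameter $n$ continues to govern the message size, the logarithmic factors and the error probability.

\begin{restatable}{theorem}{thmPerfect}\label{thm:perfect}
There is a CONGEST algorithm that, on a connected weighted network with $N\leq 4n$ nodes, with high probability computes a maximum weight perfect matching or reports that no perfect matching exists. It takes $\Ot(N\log W)$ rounds.
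\end{restatable}

The main ingredient is a structural result that does not involve the CONGEST model. For a weighted graph $H$ and a node set $U$, let $\omega_H(U)$ be the maximum weight of a perfect matching of $H-U$, or $-\infty$ if there is none. Given a set $T$ of \emph{terminals}, we call a spanning subgraph $H'$ of $H$ a \emph{$T$-sparsifier} if $\omega_{H'}(U)=\omega_H(U)$ for all $U\subseteq T$.

\begin{restatable}{theorem}{thmSparse}\label{thm:sparse}
Let $H$ be a weighted graph on $h$ nodes and let $T$ be a set of $k$ terminals. Then $H$ has a $T$-sparsifier of maximum degree at most $k+1$. For $\eta\in(0,1)$, one can be found with probability at least $1-\eta$ in time $\poly(h,W,\log(1/\eta))$.
\end{restatable}

The dependence on $k$ is the right one: a star whose $k$ leaves are the terminals must keep all its edges.

\subsection{Related Work}

\paragraph{Distributed Matching Algorithms}
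The closest earlier result is the $\Ot(\mu)$-round algorithm of Izumi, Kitamura, and Yamaguchi~\cite{IKY24} for unweighted general graphs. It improved on the bounds $O(\mu^2)$ of Ben-Basat, Kawarabayashi, and Schwartzman~\cite{BKS19} and $O(\mu^{3/2})$ of Kitamura and Izumi~\cite{KI22}. For unweighted bipartite graphs, Ahmadi, Kuhn, and Oshman~\cite{AKO18} had obtained $O(\mu\log\mu)$. These near-linear bounds rely on the existence of short augmenting paths, which fails once the paths have to be of optimal weight. \autoref{thm:main} matches them, up to factors polylogarithmic in $n$, for arbitrary polynomially bounded weights.

For weighted general graphs, Huang and Su~\cite{HS23} compute a $(1-\epsilon)$-approximation in $\poly(1/\epsilon,\log n)$ rounds. An exact answer requires $\epsilon$ of order $1/(nW)$, where this no longer beats the trivial algorithm.

\paragraph{General Matching in Other Models}
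The weighted problem was first solved in polynomial time by Edmonds~\cite{Edm65}, and scaling solves it in $O(m\sqrt n\log(nW))$ time~\cite{DPS18}. Recent preprints give running times $n^{2+o(1)}$~\cite{LLZ26} and $(n+m)^{1+o(1)}$~\cite{OAI26}, and a two-party protocol with $\Ot(n^{3/2})$ bits~\cite{CJSY26}. These three concern unweighted matching, and we use none of them.

\paragraph{Rank Bounds and Terminal Sparsifiers}
Encoding matchings by Pfaffians goes back to Tutte~\cite{Tut47}, and encoding weights by exponents is standard~\cite{KUW86}. Assadi, Khanna, Li, and Tannen~\cite{AKLT15} compress the Tutte matrix of an unweighted graph with $k$ terminals to a sketch of size $\Ot(k^2)$. Eppstein and Vazirani~\cite{EV21} construct matching-mimicking networks for a bounded number of terminals. Keeping only a basis of a set of candidates is the principle of representative sets~\cite{KW20,BCKN15}, and choosing a basis by degrees is the greedy algorithm for valuated matroids~\cite{DW92}. \autoref{thm:sparse} belongs to this line of work. What we need from it, and have not seen elsewhere, is a bound that is linear in $k$, holds for every single node, and does not depend on the weights.

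\paragraph{Expanders and Routing}
Our routing procedure is assembled from known ideas: distributed expander decomposition~\cite{CS20}, routing in expanders by random walks~\cite{GKS17}, and random delays~\cite{LMR94}. Expander routing usually loses a factor $n^{o(1)}$. We avoid this loss because we can afford $\Ot(N)$ rounds of preprocessing.

\section{Overview and Techniques}

\subsection{Perfect Matching Solver}

The algorithm maintains a subgraph $H$ of the network with the same optimum and deletes edges from it until one node can collect $H$. All edges of the network remain available for communication. There are three parts.

\begin{enumerate}[(1)]
\item \emph{Sparsifying.} Suppose that only $k$ edges leave a node set $X$. Then $X$ has at most $k$ terminals. By \autoref{thm:sparse}, a node that knows $H[X]$ can reduce all degrees in $X$ to $O(k)$.
\item \emph{Routing.} Suppose that every node $v$ wants to send to one destination about as many messages as there are edge-disjoint paths between the two. Each sender loads an edge $O(1)$ times and each path has fewer than $N$ edges. So all senders together should need only $\Ot(N)$ rounds. We achieve this in \autoref{sc:routing}.
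\item \emph{Scheduling.} The two parts complement each other. A small cut prevents a node from sending many edges, but the same cut shows that few of its edges matter. A Gomory--Hu tree lets us alternate between the two in only $O(\log^2 n)$ stages.
\end{enumerate}

The rank enters in part (1). Fix a node $v$. For each of the $2^k$ sets $U\subseteq T$, the best partner of $v$ in $H-U$ is given by the largest coordinate of a vector of Pfaffians, where size is measured by degree. All these vectors satisfy the linear equations given by the non-terminal rows of the Tutte matrix. Hence they lie in one space of dimension at most $k+1$.

Over the reals, Lewis weights of total mass equal to the dimension approximately control all coordinates of such a space. Degrees satisfy $\deg(a+b)\leq\max\{\deg a,\deg b\}$, so in our setting errors do not add up, and $k+1$ coordinates control all others exactly. The corresponding edges are the only ones that $v$ needs.

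\subsection{Maximum Weight Matching}

A standard doubling of the graph turns maximum weight matching into a perfect matching problem, which gives $\Ot(n\log W)$ rounds. To replace $n$ by $\mu$, we take a vertex cover of size at most $2\mu$ and show that only $2\mu$ nodes outside it are needed. We find these nodes by sampling and filtering in the style of~\cite{Cla95,KKT95}, using $O(\log n)$ matching computations on subnetworks with $\Ot(\mu)$ nodes. The details are in \autoref{app:matching}.

\section{A Distributed Perfect Matching Solver}\label{sc:solver}

In this section and the next, $G=(V,E,w)$ is a connected network with $N\geq2$ nodes. The nodes can determine $N$ in $O(N)$ rounds. We prove the following.

\thmPerfect*

\paragraph{Definitions and Set-Up}
For $X\subseteq V$, let $\partial X$ be the set of edges of $G$ with exactly one endpoint in $X$. We write $d_H(v)$ for the degree of a node $v$ in a graph $H$. Logarithms have base two. Apart from the final report that no perfect matching exists, all our communication goes through the next lemma, which we prove in \autoref{sc:routing}.

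\begin{restatable}{lemma}{lmRouting}\label{lm:routing}
After $\Ot(N)$ rounds, with high probability, all nodes know the same capacitated multigraph on $V$, called the \emph{skeleton}, with the following properties. Let $c(X)$ be the capacity of the cut $(X,V\setminus X)$ in the skeleton, and let $\kappa(u,v)$ be the minimum capacity of a cut separating $u$ from $v$.
\begin{enumerate}[(i)]
\item We have $|\partial X|\leq c(X)$ for all $X\subseteq V$, and $c(\{v\})<4N$ for all $v\in V$.
\item Suppose that all nodes know a set $V'\subseteq V$ and a destination $\sigma(v)\neq v$ for every $v\in V'$. Suppose that each $v\in V'$ holds at most $8\kappa(v,\sigma(v))$ messages of $O(\log(nW))$ bits for $\sigma(v)$. Then, with high probability, $\Ot(N\log W)$ rounds suffice to deliver all messages and to return a reply of the same size for each.
\end{enumerate}
\end{restatable}

Let $\K=\mathbb Q(z)$ be the field of rational functions in one variable. For nonzero polynomials $p$ and $q$, set $\deg(p/q):=\deg p-\deg q$, and set $\deg 0:=-\infty$. For all $a,b\in\K$ we have
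\begin{equation}\label{eq:ultra}
\deg(ab)=\deg a+\deg b\qquad\text{and}\qquad \deg(a\pm b)\leq\max\{\deg a,\deg b\}.
\end{equation}
A maximum over the empty set is $-\infty$.

Let $A$ be a skew-symmetric matrix with ordered index set, and let $A[Z]$ be its principal submatrix on $Z$. We use three standard facts about Pfaffians, see for example~\cite{Knu96}.
\begin{enumerate}[(P1)]
\item If $|Z|$ is even, then $\Pf A[Z]$ is the sum of $\pm\prod_{\{a,b\}\in M,\,a<b}A_{ab}$ over all partitions $M$ of $Z$ into pairs. In particular, $\Pf A[\emptyset]=1$.
\item If $|Z|$ is even, then $\det A[Z]=(\Pf A[Z])^2$.
\item If $Z=\{u_1<\dots<u_q\}$ with $q$ odd, then the vector $p$ with $p_{u_j}:=(-1)^j\Pf A[Z\setminus\{u_j\}]$ satisfies $A[Z]\,p=0$.
\end{enumerate}
For (P3), note that the $i$-th entry of $A[Z]\,p$ is, up to sign, the first-row expansion of the Pfaffian of $A[Z]$ with a copy of the index $u_i$ placed in front. That matrix has two equal rows, so its Pfaffian vanishes.

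\paragraph{Selecting Rows}
We begin with our counterpart of Lewis weights. It is computed by Gaussian elimination, with pivots chosen by degree. We write $Y_u$ for row $u$ of a matrix $Y$.

\begin{algorithm}[H]
\caption{\textsc{SelectRows}$(Y)$}
\lIf{$Y=0$}{\Return{$\emptyset$}}
Let $Y_{ij}$ be an entry of maximum degree.\\
For every row $u$, set $\gamma_u:=Y_{uj}/Y_{ij}$ and $Y'_u:=Y_u-\gamma_uY_i$.\\
\Return{$\{i\}\cup\textsc{SelectRows}(Y')$}
\end{algorithm}

\begin{lemma}\label{lm:rows}
Let $Y$ be a matrix over $\K$ with $d$ columns. Then \textsc{SelectRows}$(Y)$ returns a set $J$ of at most $d$ rows such that, for every $a\in\K^d$ and every row $u$,
\[
\deg (Ya)_u\leq\max_{u'\in J}\deg (Ya)_{u'}.
\]
\end{lemma}
\begin{proof}
Column $j$ of $Y'$ is zero, and zero columns of $Y$ remain zero. So the recursion has depth at most $d$, and $|J|\leq d$.

We prove the inequality by induction along the recursion. It is trivial for $Y=0$. Otherwise, let $J'$ be the set returned for $Y'$, and let $\Delta:=\max_{u'\in J}\deg(Ya)_{u'}$. By the choice of the pivot, $\deg\gamma_u\leq0$ for all $u$. For $u'\in J'$, the entry $(Y'a)_{u'}=(Ya)_{u'}-\gamma_{u'}(Ya)_i$ has degree at most $\Delta$ by~\eqref{eq:ultra}. By induction, every entry of $Y'a$ has degree at most $\Delta$. Hence so does $(Ya)_u=(Y'a)_u+\gamma_u(Ya)_i$.
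\end{proof}

\paragraph{Computing a Sparsifier}
We treat the nodes one at a time and use \textsc{SelectRows} to decide which edges a node keeps. Fix an order on the nodes of $H$, and let $h$ be their number and $k=|T|$.

\begin{algorithm}[H]
\caption{\textsc{Sparsify}$(H,T,\eta)$}
\For{each node $v$ of $H$}{
For every edge $e$ of $H-v$, draw $\xi_e$ uniformly from $\{1,\dots,\lceil h^22^k/\eta\rceil\}$.\\
Let $A$ be the matrix indexed by the nodes of $H-v$, with $A_{ab}=-A_{ba}=\xi_{ab}z^{w(ab)}$ for every edge $ab$ with $a<b$, and with zeros elsewhere.\\
Let $I:=V(H)\setminus(T\cup\{v\})$, and let the columns of $F$ be a basis of $\{p:(Ap)_a=0\text{ for all }a\in I\}$.\\
\lIf{$F$ has more than $k+1$ columns}{$J:=\emptyset$}
\lElse{$J:=\textsc{SelectRows}(Y)$, where $Y_u:=z^{w(vu)}F_u$ for every neighbor $u$ of $v$}
Delete from $H$ all edges $vu$ with $u\notin J$.
}
\Return{$H$}
\end{algorithm}

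\thmSparse*
\begin{proof}
By \autoref{lm:rows}, a node has at most $k+1$ edges after its iteration, and later iterations only delete edges. So the degree bound always holds.

Consider the iteration for $v$, and let $H$ be the graph at its start. Fix $U\subseteq T$. We show that the iteration is unlikely to change $\omega_H(U)$. This is clear if $v\in U$ or $\omega_H(U)=-\infty$. Otherwise, let $u^*$ be the partner of $v$ in a fixed maximum weight perfect matching of $H-U$, so that
\[
\omega_H(U)=w(vu^*)+\omega_H(U\cup\{v,u^*\}).
\]
The set $Z:=V(H)\setminus(U\cup\{v\})$ has odd size and contains $I$. Let $p$ be the vector of (P3) for $Z$, extended by zeros on $U$. Then $(Ap)_a=0$ for all $a\in Z$, so $p=Fg$ for some vector $g$ over $\K$.

By (P1), $p_u$ is a signed sum of terms $z^{w(M)}\prod_{e\in M}\xi_e$, one for each perfect matching $M$ of $H[Z\setminus\{u\}]$. Hence
\begin{equation}\label{eq:degp}
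\deg p_u\leq\omega_H(U\cup\{v,u\})\qquad\text{for all }u\in Z.
\end{equation}
Distinct matchings give distinct monomials in $\xi$. So the coefficient of $z^{\omega_H(U\cup\{v,u^*\})}$ in $p_{u^*}$ is a nonzero polynomial in $\xi$ of degree at most $h$. By the Schwartz--Zippel lemma~\cite{Sch80}, it vanishes with probability at most $\eta/(h2^k)$. Assume that it does not vanish. Then \eqref{eq:degp} is an equality for $u=u^*$.

In particular $p_{u^*}\neq0$, so $A[Z\setminus\{u^*\}]$ is nonsingular by (P2). Therefore the rows of $A$ indexed by $I\setminus\{u^*\}$ are linearly independent. The number of columns of $F$ is thus at most
\[
(h-1)-(|I|-1)=|T\setminus\{v\}|+1\leq k+1,
\]
and the algorithm calls \textsc{SelectRows}. We have $(Yg)_u=z^{w(vu)}p_u$. By \autoref{lm:rows}, some $u\in J$ satisfies
\[
w(vu)+\deg p_u\geq w(vu^*)+\deg p_{u^*}=\omega_H(U).
\]
Then $p_u\neq0$, so $u\in Z$. By \eqref{eq:degp}, the edge $vu$ together with an optimal perfect matching of $H[Z\setminus\{u\}]$ is a perfect matching of $H-U$ of weight at least $\omega_H(U)$. None of its edges is deleted in this iteration. So $\omega_H(U)$ is preserved.

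A union bound over the $h$ iterations and the $2^k$ sets $U$ shows that the output is a $T$-sparsifier with probability at least $1-\eta$. In particular, a sparsifier with the stated degree bound exists. Finally, both $F$ and $J$ are computed by Gaussian elimination, in which every intermediate entry is a ratio of two minors of the input matrix~\cite{Edm67}. Hence all numerators and denominators have degree $\poly(h)\cdot W$ and coefficients of polynomially many bits, which gives the running time.
\end{proof}

The next lemma allows us to use a sparsifier for one part of a larger graph.

\begin{lemma}\label{lm:replace}
Let $X$ be a set of nodes of a graph $H$, and let $T$ be the set of nodes of $X$ with a neighbor outside $X$. Replacing $H[X]$ by a $T$-sparsifier of $H[X]$ does not change $\omega_H(\emptyset)$.
\end{lemma}
\begin{proof}
Deleting edges cannot increase $\omega_H(\emptyset)$. Conversely, let $M$ be a perfect matching of $H$, and let $U\subseteq T$ be the set of nodes of $X$ that $M$ matches to nodes outside $X$. The edges of $M$ inside $X$ form a perfect matching of $H[X]-U$. We can exchange them for edges of the sparsifier that cover the same nodes and have at least the same weight.
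\end{proof}

\paragraph{Algorithm}
Every node computes the same Gomory--Hu tree $\T$ of the skeleton~\cite{GH61} and roots it at the same node $r$. For $x\neq r$, let $\T_x$ be the node set of the subtree rooted at $x$, and let $c_x:=c(\T_x)$. We count a node among its own ancestors. The property of the tree that we use is that, whenever $x\neq v$ is an ancestor of $v$,
\begin{equation}\label{eq:gh}
\kappa(v,x)=\min\{c_y: y\neq x\text{ lies on the tree path from }v\text{ to }x\}.
\end{equation}
Since $G$ is connected, \autoref{lm:routing}(i) gives $c_x\geq1$. Applying \eqref{eq:gh} to $x$ and its parent gives $c_x\leq c(\{x\})<4N$. Let $\lambda(x)$ be the power of two with
\[
c_x<\lambda(x)\leq2c_x,
\]
so that $2\leq\lambda(x)<8N$.

We also use the heavy path decomposition of $\T$~\cite{ST83}. Every node that is not a leaf designates a child with a largest subtree as \emph{heavy}; its other children are \emph{light}. The \emph{level} $\ell(x)$ is the number of light ancestors of $x$, so $\ell(x)\leq\log N$. The nodes of $\T_x$ with level $\ell(x)$ form a path going down from $x$, and all other nodes of $\T_x$ have a larger level.

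A \emph{stage} is a pair $(\ell,\lambda)$. Its \emph{leaders} are the nodes $x\neq r$ with $\ell(x)=\ell$ and $c_x<\lambda$. The \emph{region} $X_x$ of a leader $x$ is the set of nodes whose nearest ancestor among the leaders is $x$. The regions of a stage are disjoint, and every node can compute them internally. In the algorithm below, every node keeps track of which of its edges belong to $H$.

\begin{algorithm}[H]
\caption{\textsc{PerfectMatching}$(G)$}
Compute the skeleton and the tree $\T$. Set $H:=G$.\\
\For{$\ell=\lfloor\log N\rfloor,\dots,1,0$}{
\For{$\lambda=2^{\lfloor\log (8N)\rfloor},\dots,4,2$}{
\For{all leaders $x$ of stage $(\ell,\lambda)$ in parallel}{
Every $v\in X_x\setminus\{x\}$ sends its edges in $H$, with their weights, to $x$.\label{line:gather}\\
Node $x$ runs \textsc{Sparsify}$(H[X_x],T,1/\poly n)$, where $T$ is the set of nodes of $X_x$ with an $H$-neighbor outside $X_x$.\\
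Node $x$ replies to each message whether that edge was deleted, and $H$ is updated.
}}}
Every $v\neq r$ sends its edges in $H$, with their weights, to $r$.\label{line:final}\\
Node $r$ computes a maximum weight perfect matching of $H$ and replies to each message whether that edge is used. If there is none, $r$ broadcasts this fact.
\end{algorithm}

We first bound the degrees after a stage, and then show that these bounds make every transmission affordable.

\begin{lemma}\label{lm:degree}
Let $y\neq r$. From the end of stage $(\ell(y),\lambda(y))$ onwards, every $v\in\T_y$ satisfies $d_H(v)\leq 8c_y$.
\end{lemma}
\begin{proof}
Write $\lambda=\lambda(y)$. The node $y$ is a leader of this stage, so $v$ belongs to the region $X_x$ of some leader $x$. All leaders in $\T_x$ have the same level as $x$, and so they lie on one path going down from $x$. Hence either $X_x=\T_x$, or $X_x=\T_x\setminus\T_{x'}$, where $x'$ is the next leader on that path. By \autoref{lm:routing}(i), we have $|\partial\T_x|\leq c_x<\lambda$, and likewise for $x'$. In both cases $|\partial X_x|\leq2\lambda-1$.

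So \textsc{Sparsify} is called with at most $2\lambda-1$ terminals, and it leaves $v$ with at most $2\lambda$ edges inside $X_x$. At most $2\lambda-1$ further edges of $v$ leave $X_x$. Thus $d_H(v)<4\lambda\leq8c_y$. Degrees never increase afterwards.
\end{proof}

\begin{lemma}\label{lm:affordable}
Whenever a node $v$ sends its edges to a node $x$ in line~\ref{line:gather}, or to $x=r$ in line~\ref{line:final}, we have $d_H(v)\leq8\kappa(v,x)$.
\end{lemma}
\begin{proof}
By \eqref{eq:gh}, we have $\kappa(v,x)=c_y$ for some $y\neq x$ on the tree path from $v$ to $x$. Since $v\in\T_y$, it suffices by \autoref{lm:degree} to show that stage $(\ell(y),\lambda(y))$ is already over. This is clear in line~\ref{line:final}.

Consider line~\ref{line:gather} in stage $(\ell,\lambda)$. As $x$ is the nearest leader among the ancestors of $v$, the node $y$ is not a leader. As $y\in\T_x$, we have $\ell(y)\geq\ell$. So either $\ell(y)>\ell$, or $\ell(y)=\ell$ and $\lambda(y)>c_y\geq\lambda$. In both cases the stage of $y$ comes earlier.
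\end{proof}

\begin{proof}[Proof of \autoref{thm:perfect}]
By \autoref{lm:affordable}, each of the $O(\log^2n)$ stages, and also the final step, is one application of \autoref{lm:routing}(ii). The skeleton and the possible broadcast take $\Ot(N)$ rounds. The total is $\Ot(N\log W)$ rounds.

There are $\Ot(N)$ calls to \textsc{Sparsify} and to the routing procedure, so with high probability all of them succeed. A deleted edge has both endpoints in the same region, so both learn of the deletion. Deletions inside one region change neither the induced graph nor the terminals of another region of the same stage. We can therefore apply \autoref{lm:replace} to the regions one after another, and we find that $\omega_H(\emptyset)=\omega_G(\emptyset)$ throughout. The matching that $r$ computes, for instance with Edmonds' algorithm~\cite{Edm65}, is thus optimal in $G$.
\end{proof}

\section{Routing along the Skeleton}\label{sc:routing}

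It remains to prove the routing lemma. We split the network into expanders and replace each of them by a weighted clique, as is common in graph sparsification. These cliques have a short description, so all nodes can learn them and plan routes on them. One step in a clique is then carried out by a random walk that is conditioned to end at the right node.

A graph $K$ has \emph{conductance} at least $\phi$ if, for every node set $S$, at least $\phi\min\{d_K(S),d_K(V(K)\setminus S)\}$ edges leave $S$. Here $d_K(S)$ is the sum of the degrees in $S$. We use the following result of Chang and Saranurak.

\begin{theorem}[\cite{CS20}]\label{thm:expander}
For some $\phi=1/\poly\log n$, there is a CONGEST algorithm that takes $\poly\log n$ rounds and, with high probability, finds node-disjoint subgraphs of conductance at least $\phi$ that together contain at least half of the edges of the input graph.
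\end{theorem}

We apply \autoref{thm:expander} $O(\log n)$ times, each time to the edges that are not yet covered. This partitions $E$ into subgraphs of conductance at least $\phi$, which we call \emph{clusters}. We ignore clusters without edges. Every node belongs to $O(\log n)$ clusters.

For a node $u$ of a cluster $K$, let $\hat d_K(u)$ be the power of two with $2d_K(u)\leq\hat d_K(u)<4d_K(u)$. Let $\hat d_K(S)$ be the sum of these values over a set $S$, and let $\pi_K(u):=\hat d_K(u)/\hat d_K(V(K))$. Consider the random walk $P_K$ that moves from $u$ along each edge of $K$ at $u$ with probability $1/\hat d_K(u)$, and otherwise stays at $u$. It is reversible with stationary distribution $\pi_K\geq1/(2N^2)$, it stays put with probability at least $1/2$, and its conductance is $\Phi\geq\phi/4$. For such a walk, Sinclair and Jerrum~\cite{SJ89} show that
\[
\left|\frac{P_K^\tau(u,v)}{\pi_K(v)}-1\right|\leq\frac{(1-\Phi^2/2)^\tau}{\min_{u'}\pi_K(u')}.
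\]
So we can fix $\tau=O(\phi^{-2}\log n)$ such that $P^\tau_K(u,v)\geq\pi_K(v)/2$ for every cluster $K$ and all its nodes $u,v$.

The skeleton has one edge for every cluster $K$ and every pair $u\neq v$ of its nodes. The capacity of this edge is
\begin{equation}\label{eq:cap}
c_K(u,v):=\frac{\hat d_K(u)\,\hat d_K(v)}{\hat d_K(V(K))}=\hat d_K(u)\,\pi_K(v)\leq2\,\hat d_K(u)\,P_K^\tau(u,v).
\end{equation}

For each $v\in V'$, all nodes compute the same acyclic flow $f_v$ of value $\kappa(v,\sigma(v))$ from $v$ to $\sigma(v)$ in the skeleton. Time is divided into $2N$ \emph{epochs} of $\tau$ \emph{steps} each. Every message moves according to the following rule, independently of all other messages.

\begin{algorithm}[H]
\caption{\textsc{Route} (one message of $v$)}
Wait for a uniformly random number of epochs in $\{0,\dots,N-1\}$.\\
\While{the current node $u$ is not $\sigma(v)$}{
Choose a skeleton edge leaving $u$, with probability proportional to its flow in $f_v$. Let $K$ be its cluster and $u'$ its other endpoint.\\
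\For{$i=\tau,\dots,1$}{
In one step, move from the current node $x$ to node $y$ with probability $P_K(x,y)\,P_K^{i-1}(y,u')/P_K^i(x,u')$.
}}
\end{algorithm}

\lmRouting*
\begin{proof}
\emph{Preprocessing.} Each cluster names itself by its iteration number and the smallest identifier among its nodes, which is found by flooding. The skeleton is determined by the $O(N\log n)$ triples $(u,K,\hat d_K(u))$. We broadcast them over a BFS tree in $\Ot(N)$ rounds.

Next, each node $x$ of a cluster $K$ computes the rows $P_K^i(x,\cdot)$ for $i\leq\tau$. To do so, it sends row $i$ to its neighbors in $K$, and it obtains row $i+1$ as $\sum_yP_K(x,y)P_K^i(y,\cdot)$. All transition probabilities have powers of two below $4N$ as denominators, so each entry is represented exactly by $O(\tau\log n)$ bits. The clusters are edge-disjoint and work in parallel, so this takes $O(N\tau^2)$ rounds. Now every node knows its own rows and those of its neighbors, which is all that \textsc{Route} requires.

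\emph{Property (i).} Let $X\subseteq V$ and let $K$ be a cluster. Put $S:=X\cap V(K)$ and $S':=V(K)\setminus X$. The contribution of $K$ to $c(X)$ is
\[
\frac{\hat d_K(S)\,\hat d_K(S')}{\hat d_K(S)+\hat d_K(S')}\geq\tfrac12\min\{\hat d_K(S),\hat d_K(S')\}\geq\min\{d_K(S),d_K(S')\}.
\]
This is at least the number of edges of $K$ in $\partial X$. Summing over the clusters gives $c(X)\geq|\partial X|$. Moreover, $c(\{v\})\leq\sum_K\hat d_K(v)<4d_G(v)<4N$.

\emph{Property (ii).} We first let the messages move without any bandwidth restriction. The probabilities in the inner loop of \textsc{Route} telescope. So one epoch follows a given walk $u=x_0,x_1,\dots,x_\tau=u'$ with probability
\begin{equation}\label{eq:bridge}
\frac{1}{P_K^\tau(u,u')}\prod_{j=1}^\tau P_K(x_{j-1},x_j),
\end{equation}
and it always ends at $u'$. Since $f_v$ is acyclic, a message of $v$ arrives after at most $N-1$ skeleton edges, and hence within $2N$ epochs. By flow conservation and induction along a topological order, it uses a directed skeleton edge $e$ with probability $f_v(e)/\kappa(v,\sigma(v))$. Its delay is independent of its route. So the probability that it uses $e$ in one particular epoch is at most a $1/N$ fraction of this.

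There are at most $N$ senders, each with at most $8\kappa(v,\sigma(v))$ messages, and $f_v(e)$ is at most the capacity of $e$. Hence, in any one epoch, the expected number of messages that go from $u$ to $u'$ in cluster $K$ is at most $8c_K(u,u')$.

Now fix an epoch, a step $j\in\{1,\dots,\tau\}$ of that epoch, and an edge $xy$ of $G$. The edge belongs to exactly one cluster $K$, which we omit from the notation. By \eqref{eq:bridge} and \eqref{eq:cap}, the expected number of messages that move from $x$ to $y$ in this step is at most
\begin{align*}
\sum_{u\neq u'}8c(u,u')\,\frac{P^{j-1}(u,x)\,P(x,y)\,P^{\tau-j}(y,u')}{P^\tau(u,u')}
&\leq16\sum_u\hat d(u)P^{j-1}(u,x)\,P(x,y)\sum_{u'}P^{\tau-j}(y,u')\\
&=16\,\hat d(x)\,P(x,y)=16.
\end{align*}
In the last line we used that $\hat d$ is proportional to the stationary distribution. The messages are independent. By a Chernoff bound and a union bound, with high probability no edge carries more than $O(\log n)$ messages in any step.

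A message carries an $O(\log n)$-bit header with its sender, its index, and the current values of $K$ and $u'$. So it suffices to allot $O(\log(nW))$ rounds to each step, for a total of $O(N\tau\log(nW))$ rounds. Every node records the messages that it forwards, and the replies follow the same schedule backwards.
\end{proof}

\appendix
\section{Maximum Weight Matching}\label{app:matching}

Here we derive \autoref{thm:main} and \autoref{cor:path} from \autoref{thm:perfect}. From now on, $G$ is the input network on $n$ nodes.

\begin{lemma}\label{lm:double}
A maximum weight matching of a subgraph of $G$ with at most $N\leq n$ nodes can be computed, with high probability, in $\Ot(N\log W)$ rounds.
\end{lemma}
\begin{proof}
We treat the connected components in parallel. Take two copies of a component, and join each node to its own copy by an edge of weight zero. The component can simulate this network with constant overhead. A perfect matching of the new network restricts to a matching in each copy. Conversely, any matching, used in both copies, extends to a perfect matching of twice its weight. So the perfect matching found by \autoref{thm:perfect} restricts to a maximum weight matching in the first copy.
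\end{proof}

For $N=n$, this already gives $\Ot(n\log W)$ rounds. To obtain the bound in terms of $\mu$, compute a maximal matching in $O(\log n)$ rounds~\cite{II86}. Let $C$ be the set of its endpoints and let $Q:=V\setminus C$. Then $|C|\leq2\mu$, and $Q$ is an independent set. Every second edge of a shortest path forms a matching, so $D\leq2\mu$, and all nodes can learn $|C|$ in $O(\mu)$ rounds.

For $X\subseteq C$ and $R\subseteq Q$, let $\nu(X,R)$ be the maximum weight of a matching all of whose edges go between $X$ and $R$. We say that a subset $B\subseteq R$ \emph{represents} $R$ if $\nu(X,B)=\nu(X,R)$ for all $X\subseteq C$. This relation is transitive. We say that $q\in Q$ \emph{violates} $B$ if $\nu(C,B\cup\{q\})>\nu(C,B)$.

\begin{lemma}\label{lm:represent}
Let $R\subseteq Q$.
\begin{enumerate}[(a)]
\item If $M$ is a maximum weight matching between $C$ and $R$, then the set of nodes of $R$ covered by $M$ represents $R$.
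\item If $B\subseteq R$, and $Y$ is the set of nodes of $R$ that violate $B$, then $B\cup Y$ represents $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Fix $X\subseteq C$. Among the maximum weight matchings between $X$ and $R$, let $M'$ minimize $|M\triangle M'|$. Suppose that $M'$ covers a node $q\in R$ that $M$ does not cover. The component of $q$ in $M\triangle M'$ is a path $P$ that starts at $q$ and enters each of its nodes in $C$ by an edge of $M'$. So these nodes lie in $X$. Hence $M'\triangle P$ is a matching between $X$ and $R$, and $M\triangle P$ is a matching between $C$ and $R$. Their weights sum to $w(M)+w(M')$, so both are optimal. But $M'\triangle P$ is closer to $M$ than $M'$ is, a contradiction.

(b) Let $q\in R\setminus(B\cup Y)$. An optimal matching between $C$ and $B$ is also optimal between $C$ and $B\cup\{q\}$. By (a), $B$ represents $B\cup\{q\}$. Now take any matching between a set $X\subseteq C$ and $R$, and let $X'\subseteq X$ be the set of nodes that it matches into $B\cup\{q\}$. We can replace the edges at $X'$ by an optimal matching between $X'$ and $B$. This loses no weight, avoids $q$, and uses no new node outside $B$. Doing so for each such $q$ in turn gives a matching between $X$ and $B\cup Y$ of at least the original weight.
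\end{proof}

\begin{lemma}\label{lm:violators}
Suppose that the nodes know a maximum weight matching $M$ between $C$ and $B$ that covers $B$. Then, in $O(\mu\log W)$ rounds, every node of $Q$ can decide whether it violates $B$.
\end{lemma}
\begin{proof}
For $x\in C$, let $\rho_x:=\nu(C,B)-\nu(C\setminus\{x\},B)$. A node of $B$ never violates $B$. Any other node $q\in Q$ does so exactly if $w(qx)>\rho_x$ for some neighbor $x$. So it suffices that each $x\in C$ computes $\rho_x$ and tells its neighbors.

Direct the edges of $M$ from $C$ to $B$ and give them length $w$. Direct the other edges between $C$ and $B$ from $B$ to $C$ and give them length $-w$. As $M$ is optimal, there is no negative cycle. Call a node a \emph{target} if it lies in $B$, or if it lies in $C$ and is not covered by $M$. We claim that $\rho_x$ is the distance from $x$ to the set of targets.

If $x$ is not covered, both quantities are zero. Otherwise, for every directed path $P$ from $x$ to a target, $M\triangle P$ is a matching that avoids $x$, and its weight is $w(M)$ minus the length of $P$. Conversely, let $M'$ be an optimal matching between $C\setminus\{x\}$ and $B$. The component of $x$ in $M\triangle M'$ is such a path $P$, and
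\[
w(M\triangle P)=w(M)+w(M')-w(M'\triangle P)\geq w(M').
\]
This proves the claim. The digraph has at most $2|C|$ nodes, so $O(\mu)$ iterations of Bellman--Ford compute all these distances.
\end{proof}

\thmMain*
\begin{proof}
Let $R_0:=Q$, and let $R_{i+1}$ contain each node of $R_i$ independently with probability $1/2$. With high probability, $R_L=\emptyset$ for some fixed $L=O(\log n)$. Set $B_L:=\emptyset$. For $i=L-1,\dots,0$, we do the following.
\begin{enumerate}[(1)]
\item Using \autoref{lm:violators}, determine the set $Y_i$ of nodes of $R_i$ that violate $B_{i+1}$.
\item Using \autoref{lm:double}, compute a maximum weight matching between $C$ and $B_{i+1}\cup Y_i$. Let $B_i$ be the set of nodes of $Q$ that it covers.
\end{enumerate}
The matching of step (2) is the one that \autoref{lm:violators} needs in the next iteration. We have $B_i\subseteq R_i$ and $|B_i|\leq|C|$. By the two parts of \autoref{lm:represent} and transitivity, $B_i$ represents $R_i$.

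We claim that $|Y_i|=O(|C|\log n)$ with high probability. Condition on $R_i$. There are at most $(n+1)^{|C|}$ sets $B\subseteq Q$ of size at most $|C|$. If such a set has at least $s$ violators in $R_i$, then $R_{i+1}$ misses all of them with probability at most $2^{-s}$. For a suitable $s=O(|C|\log n)$, a union bound shows that with high probability this happens for no such set. But no node of $R_{i+1}$ violates $B_{i+1}$, because $B_{i+1}$ represents $R_{i+1}$. So $|Y_i|<s$, and every iteration takes $\Ot(\mu\log W)$ rounds.

In the end, $B_0$ represents $Q$. Take a maximum weight matching of $G$, and let $X\subseteq C$ be the set of nodes that it matches into $Q$. Since $Q$ is independent, all its other edges lie inside $C$. We can replace the edges at $X$ by an optimal matching between $X$ and $B_0$ without losing weight. So $G[C\cup B_0]$ contains a maximum weight matching of $G$. This subgraph has at most $4\mu$ nodes, and one more application of \autoref{lm:double} finishes the algorithm.
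\end{proof}

For the corollary, we adapt the classical reduction from undirected shortest paths to matching (see~\cite{Sch03}) so that it creates only $O(n)$ nodes.

\corPath*
\begin{proof}
We build a graph $G'$ as follows. Each of $s$ and $t$ has one copy. Every other node has two copies, joined by an edge of weight zero. For an edge $uv$ of nonnegative weight, join every copy of $u$ to every copy of $v$ with weight $w(uv)$. For an edge $e=uv$ of negative weight, add two nodes $e_u$ and $e_v$, joined by an edge of weight zero. Join $e_u$ to the copies of $u$ with weight $w(e)$, and join $e_v$ to the copies of $v$ with weight zero.

The negative edges form a forest, so $G'$ has at most $4n$ nodes, and it is connected. Each node $u$ simulates its copies and the nodes $e_u$. Every edge of $G$ then carries at most four edges of $G'$, so the overhead is constant.

A perfect matching of $G'$ gives a multiset of edges of $G$ with the same weight. In it, $s$ and $t$ have degree one, all other nodes have degree zero or two, and no negative edge appears twice. Such a multiset consists of a simple $s$-$t$ path, some cycles, and some doubled nonnegative edges. The cycles and the doubled edges have nonnegative weight. Conversely, every simple $s$-$t$ path gives a perfect matching of the same weight. So the path contained in a minimum weight perfect matching is a shortest one. We compute this matching by applying \autoref{thm:perfect} with negated weights, and we mark the path by following it from $s$ in $O(n)$ rounds.
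\end{proof}

\end{document}
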